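\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\g}{\mathfrak}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cK}{\mathcal K}
\newcommand{\cF}{\mathcal F}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Pf}{\operatorname{Pf}}
\newcommand{\Hom}{\operatorname{Hom}}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\title{A Density Theorem for Invariant Distributions\\ on Classical Symmetric Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
On a real reductive group, every invariant distribution is a limit of
combinations of regular semisimple orbital integrals. We prove this for
invariant tempered distributions on all classical real symmetric spaces and on
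their tangent spaces. As consequences we obtain the regularity conjecture of
A.~Aizenbud and D.~Gourevitch for archimedean classical pairs, and
G.~van~Dijk's multiplicity one conjecture for all complex groups of classical
type. A deformation of cycles replaces arbitrary test functions by Gaussians.
Their orbital integrals localize to a scheme of commuting matrices, and we show
that the ring of invariants of this scheme is reduced.
\end{abstract}

\noindent{\it Key words:} orbital integrals, symmetric spaces, relative
characters, constructible sheaves, commuting scheme, Gelfand pairs

\section{Introduction}

It helps to look first at a compact group $H$ acting linearly on a real vector
space. An invariant distribution takes the same value on a test function and on
its average over $H$. Hence it annihilates every function whose integrals over
generic orbits vanish. For the adjoint action, Kirillov's formula identifies
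the Fourier transforms of suitable orbital integrals with the irreducible
characters.

For a noncompact reductive group there is no averaging, and some orbits are not
closed. Two results of Harish-Chandra's theory show that the regular semisimple
elements still control everything. The {\em regularity theorem} says that
invariant eigendistributions are locally integrable functions \cite{HC}. The
{\em density theorem} says that a test function with vanishing regular orbital
integrals is annihilated by all invariant distributions (see \cite{Bo}).
M.~Libine's article \cite{L} illustrates how such results are used. By deforming
a characteristic cycle and evaluating a Gaussian integral, he shows that the two
character formulas of W.~Schmid and K.~Vilonen \cite{SV} agree on an open set
of regular elements. He then invokes regularity to pass to the whole Lie
algebra.

Now replace the group by a symmetric space $G/H$. Characters become
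$H$-invariant eigendistributions on $G/H$, called relative characters, and the
Lie algebra becomes the tangent space $\g q$. Here the regularity theorem is
false, since there can be eigendistributions supported on the singular set. The
density theorem is the statement that can survive. It is what one needs in
order to deduce facts about relative characters from facts about generic
orbits. It is known in the group case, for $G_\C/G_\R$ \cite{Ha}, and in rank
one cases such as \cite{Te}. J.~Sekiguchi \cite{Se} isolated a short list of
pairs to which Harish-Chandra's methods extend. In general, C.~Rader and
S.~Rallis \cite{RR} showed that the $p$-adic statement can fail, and
Remark~\ref{example} shows that care is needed over $\R$ as well.

Let $\mathcal A$ be a finite-dimensional semisimple real algebra with an
anti-involution $*$. Let $\sigma$ be an automorphism of $\mathcal A$ which
commutes with $*$ and satisfies $\sigma^2=1$. We call
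$$
G=\{g\in\mathcal A;\ gg^*=1\},\qquad H=G^\sigma
$$
a {\em classical pair}. These groups are products of full general linear,
unitary, orthogonal and symplectic groups over $\R$, $\C$ and $\mathbb H$. Up to
local isomorphism and flat factors, every symmetric space with a classical Lie
algebra arises in this way. By a {\em complex pair of classical type} we mean
a complex reductive group $G$ with no exceptional simple factor, a holomorphic
involution $\sigma$, and any open subgroup $H\subset G^\sigma$.

\begin{thm}\label{main}
Let $(G,H)$ be a classical pair or a complex pair of classical type, and let $Y$
be $\g q$ or $G/H$. If a Schwartz function $f$ on $Y$ has integral zero over
every regular semisimple $H$-orbit, then $T(f)=0$ for every $H$-invariant
tempered distribution $T$ on $Y$.
\end{thm}

\begin{cor}\label{cor1}
Let $(G,H)$ be as in Theorem~\ref{main}.

(i) The Fourier transforms of the regular orbital integrals span a weakly dense
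subspace of the invariant tempered distributions on $\g q$.

(ii) Let $g\in G$ normalize $H$ and $\g q$. Suppose that $g^2$ acts on $\g q$
as an element of $H$, and that $g$ preserves every closed $H$-orbit in $\g q$.
Then $g$ fixes every $H$-invariant tempered distribution on $\g q$. In
particular $(G,H)$ is regular in the sense of \cite{AG}.

(iii) If $g\mapsto\sigma(g)^{-1}$ preserves a dense set of regular double cosets
$HgH$, then every irreducible Casselman--Wallach representation $\pi$ of $G$
satisfies
$$
\dim\Hom_H(\pi,\C)\cdot\dim\Hom_H(\tilde\pi,\C)\le1.
$$
\end{cor}

\begin{cor}\label{cor2}
If $(G,H)$ is a complex pair of classical type and $G$ is connected, then
$\dim\Hom_H(\pi,\C)\le1$ for every irreducible Casselman--Wallach representation
$\pi$ of $G$.
\end{cor}

Aizenbud and Gourevitch \cite{AG} conjectured that all symmetric pairs are
regular. They observed that this would imply van Dijk's conjecture \cite{vD}
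that connected complex symmetric pairs are Gelfand pairs. Many individual
families are treated in \cite{AG,AG2,Ru}. To my knowledge,
Corollary~\ref{cor2} was not known in general for
$(Sp_{2p+2q},Sp_{2p}\times Sp_{2q})$, for $(SO_{2n},GL_n)$, or for the spin
groups with block subgroups; see \cite{Ru}. I do not prove density for the
exceptional pairs. For them Theorem~\ref{conditional} only gives a sufficient
condition in invariant theory.

The proof has four steps. In Section~\ref{deformation} we show that an invariant
distribution on the nilpotent cone is the same thing as an invariant functional
on polynomials times a Gaussian. This is done by deforming $\g q$ inside
$\g q_\C$, in the spirit of \cite{L} and of the Matsuki correspondence
\cite{MUV}. The use of this polynomial model goes back to R.~Howe \cite{Ho}. In
Section~\ref{integration} we localize Gaussian orbital integrals and obtain a
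division theorem. In Section~\ref{density} we combine it with two tools of
Harish-Chandra: descent, in the form given in \cite{AG}, and the action of
$\g{sl}_2$.

The last step, Lemma~\ref{reduced}, says that a certain ring of invariants is
reduced. For complex pairs it is a Chevalley restriction theorem for commuting
schemes, and cases of it are due to F.~Vaccarino \cite{Va}, T.-H.~Chen and
B.~C.~Ng\^o \cite{CN}, L.~Song, X.~Xia and J.~Xu \cite{SXX}, and S.~Nadimpalli
and S.~Pattanayak \cite{NP}. We follow them in using determinants and Pfaffians.
The schemes attached to real pairs are usually reducible, and they require an
additional argument.

\section{Setup}

Throughout, $G$ and $H$ are the groups of real points of reductive algebraic
groups, and $H$ is open in the fixed group of an involution $\sigma$ of $G$.
Complex groups are viewed as real groups. We write $\g g=\g h\oplus\g q$ for the
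eigenspace decomposition of $\sigma$. Schwartz functions and tempered
distributions on $G/H$ are understood in the semialgebraic sense, as in
\cite{AG}.

A point of $Y$ is {\em regular} if its orbit is closed and the identity
component of its stabilizer acts trivially on the normal space to the orbit. In
$\g q$ these are the semisimple elements whose centralizer in $\g q$ is abelian;
that centralizer is a {\em Cartan subspace}. A regular orbit $HX$ carries an
invariant tempered measure $O_X$. It can be normalized to vary continuously
along a transversal. We put
$$
\cK=\{f\in\cS(Y);\ O_X(f)=0\text{ for all regular }X\},
$$
and we say that {\em density holds} for $Y$ if all invariant tempered
distributions vanish on $\cK$.

Realize $G$ as a group of real matrices such that $\theta(g)={}^tg^{-1}$ is a
Cartan involution commuting with $\sigma$. Let $L=H^\theta$, and let
$\g h=\g l\oplus\g s$ be the Cartan decomposition. On $\g q$ we have the
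$H$-invariant nondegenerate form $Q(X)=\tr X^2$ and the $L$-invariant norm
$|X|^2=\tr(X\,{}^tX)$. We write $X=x+y$ with $x$ skew and $y$ symmetric, so that
$[x,y]\in\g s$. The central object of this article is the graded ring
$$
\cT=\bigl(\C[\g q]\,/\,(\text{entries of }[x,y])\bigr)^L .
$$

The {\em descendants} of $(G,H)$ are the pairs $(G_z,H_z)$ attached to the closed
orbits $Hz$ in $\g q$ or in $G/H$. Here $H_z$ is the stabilizer of $z$. The group
$G_z$ is the centralizer of $z$ if $z\in\g q$, and of $g\sigma(g)^{-1}$ if
$z=gH$. The normal space to $Hz$ is the tangent space $\g q_z$ of the descendant
\cite[\S7.2]{AG}. Classical pairs are closed under taking descendants, because
the centralizer of a semisimple element in $\mathcal A$ is a semisimple algebra.
Complex pairs of classical type are closed under it as well. So
Theorem~\ref{main} follows from the next two statements.

\begin{thm}\label{conditional}
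Consider a class of pairs closed under taking descendants. If $\cT$ is reduced
for every pair in the class, then density holds for $\g q$ and $G/H$ for every
pair in the class.
\end{thm}

\begin{lem}\label{reduced}
The ring $\cT$ is reduced for classical pairs and for complex pairs of classical
type.
\end{lem}

We will assume the lemma for now. It is proved in Section~\ref{proofreduced} and
Appendix~\ref{appendix}.

\begin{rem}\label{example}
For a real classical pair one cannot replace $H$ by its identity component. For
$(GL_3(\R),GL_2(\R)\times GL_1(\R))$ the space $\g q$ consists of pairs
$(v,w)\in\R^2\times\R^2$, and $H$ acts through $(v,w)\mapsto(gv,{}^tg^{-1}w)$,
$g\in GL_2(\R)$. Let $j$ be the rotation by a right angle. The distribution
$$
f\mapsto\int_{\R^2}\int_\R f(v,t\,jv)\operatorname{sgn}(t)\,dt\,dv
$$
transforms by $\operatorname{sgn}\det g$. The regular orbits $\{v\cdot w=c\}$,
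$c\ne0$, are connected, so their measures are invariant under all of $GL_2(\R)$.
Hence density fails for the identity component.
\end{rem}

Let $P=\C[\g q]^H$, and let $\g m\subset P$ be the ideal of polynomials
vanishing at $0$. By B.~Kostant and S.~Rallis \cite{KR}, the zero set of $\g m$
is the cone $\mathcal N$ of nilpotent elements in $\g q_\C$. It consists of
finitely many orbits of the connected complex group $H^0_\C$. Each of these
orbits is therefore stable under scaling.

We write $A^\dagger$ for the conjugate transpose of a matrix. The Jacobi identity
gives
\begin{equation}\label{identity}
[A,B^\dagger]=0\quad\Longrightarrow\quad
\tr\bigl([A,A^\dagger][B,B^\dagger]\bigr)=-\|[A,B]\|^2 .
\end{equation}

\begin{lem}\label{cartan}
Every complex point of $\operatorname{Spec}\cT$ is represented by an element of
$\g c_\C$, for some $\theta$-stable Cartan subspace $\g c\subset\g q$. The ring
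$\cT$ is a finitely generated $P$-module.
\end{lem}

\begin{proof}
Represent the point by a vector $x+y$ of minimal length in a closed
$L_\C$-orbit. Then $[x,y]=0$ and $[x,x^\dagger]+[y,y^\dagger]=0$. Take the square
norm of the second equation and apply (\ref{identity}) with $A=x$,
$B=y^\dagger$. We get
$$
\|[x,x^\dagger]\|^2+\|[y,y^\dagger]\|^2+2\|[x,y^\dagger]\|^2=0.
$$
So the real and imaginary parts of $x$ and $y$ span an abelian $\theta$-stable
subspace of $\g q$. It lies in a $\theta$-stable Cartan subspace. In particular
$x+y$ is semisimple, so $\g m$ vanishes only at the origin of
$\operatorname{Spec}\cT$. The graded Nakayama lemma gives the last assertion.
\end{proof}

\section{Deformation of the Real Cycle}\label{deformation}

In this section $(G,H)$ is an arbitrary pair. Let $\cS=\cS(\g q)$, and let
$$
\cF=\C[\g q]\,e^{-|X|^2}.
$$
This is a dense subspace of $\cS$, stable under $L$ and under the algebra $D$ of
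differential operators with polynomial coefficients. It is not stable under $H$.

\begin{prop}\label{comparison}
For every $k\ge1$, the subspace $\g h\cS+\g m^k\cS$ is closed and of finite
codimension in $\cS$, and the natural map
$$
\cF/(\g h\cF+\g m^k\cF)\longrightarrow\cS/(\g h\cS+\g m^k\cS)
$$
is an isomorphism.
\end{prop}

We will express both sides as sheaf cohomology groups and deform one into the
other. Write points of $\g q_\C$ as $a+ib$ with $a,b\in\g q$. On the open cone
$U=\{|a|>|b|\}$ consider the function $r=|b|^2/|a|^2$.

\begin{lem}\label{critical}
The restriction of $r$ to an $H^0_\C$-orbit in $\mathcal N$ has no critical
value in the interval $(0,1)$.
\end{lem}

\begin{proof}
Let $a+ib$ be a critical point with value $r_0\in(0,1)$. Then the derivatives of
$|b|^2-r_0|a|^2$ along $S$ and $iS$ vanish for all $S\in\g h$. The trace form is
nondegenerate on $\g h$, so
$$
[b,{}^tb]=r_0[a,{}^ta],\qquad c+r_0\,{}^tc=0,\quad\text{where }c=[a,{}^tb].
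$$
The second equation gives $c=r_0^2c$, hence $c=0$. Now (\ref{identity}) and the
first equation give $r_0\|[a,{}^ta]\|^2=-\|[a,b]\|^2$. Thus $a$ and $b$ are
commuting normal matrices, and $a+ib$ is semisimple. Being nilpotent, it is zero.
This contradicts $a+ib\in U$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{comparison}]
The two spaces are $\mathcal P\otimes_D\cF$ and $\mathcal P\otimes_D\cS$, where
$$
\mathcal P=D/(\g hD+\g m^kD).
$$
This right $D$-module is $H^0_\C$-equivariant and supported on finitely many
orbits. Hence it is regular holonomic in the algebraic sense
\cite[\S11.6]{HTT}. The complex
$\mathcal G=\mathcal P\otimes^{\mathbf L}_D\mathcal O^{an}_{\g q_\C}$ is
constructible along the orbits in $\mathcal N$. In particular it is conic.

We use two comparison theorems, valid for any algebraic regular holonomic module.
First, for a polynomial $n$ and for large $\rho$, the twisted de Rham complex has
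the same cohomology as a relative complex \cite[Theorem 1.1]{Sa}:
\begin{equation}\label{gauss}
\mathcal P\otimes^{\mathbf L}_D\C[\g q]e^{-n}\simeq
R\Gamma\bigl(\g q_\C,\{\operatorname{Re}n>\rho\};\mathcal G\bigr).
\end{equation}
Second,
\begin{equation}\label{whitney}
\mathcal P\otimes^{\mathbf L}_D\cS\simeq R\Gamma_c(\g q;\mathcal G).
\end{equation}
This is the comparison between the Whitney tensor product and the ordinary
tensor product \cite[Corollary 6.2]{KS2}. It is applied on the projective closure
of $\g q_\C$, to the constant sheaf on $\g q$ extended by zero.

By (\ref{whitney}), the subspace $\g h\cS+\g m^k\cS$ has finite codimension. It is
the image of a continuous map of Fr\'echet spaces, so it is closed. Since $\cF$
is dense, the map in the proposition is surjective. It remains to compare
dimensions.

In (\ref{gauss}) take for $n$ the holomorphic extension of $|X|^2$, so that
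$\operatorname{Re}n=|a|^2-|b|^2$. Because $\mathcal G$ is conic, the right hand
sides of (\ref{gauss}) and (\ref{whitney}) are the relative complexes
$$
R\Gamma(\g q_\C,U;\mathcal G)\qquad\text{and}\qquad
R\Gamma(\g q,\g q\setminus0;\mathcal G).
$$
Moreover $R\Gamma(\g q_\C;\mathcal G)\simeq\mathcal G_0\simeq
R\Gamma(\g q;\mathcal G)$; see \cite[\S3.7]{KS}. Let $\mathbb S$ be the unit
sphere in $\g q_\C$. We need to show that the restriction
$$
R\Gamma(U\cap\mathbb S;\mathcal G)\longrightarrow
R\Gamma(\g q\cap\mathbb S;\mathcal G)
$$
is an isomorphism.

The function $r:U\cap\mathbb S\to[0,1)$ is proper, and its zero fiber is
$\g q\cap\mathbb S$. The orbits induce a Whitney stratification of
$\mathcal N\cap\mathbb S$. Both $r$ and the orbits are invariant under scaling,
so by Lemma~\ref{critical} there are no stratified critical values in $(0,1)$. By
Thom's isotopy lemma, $R\Gamma(\{r<t\}\cap\mathbb S;\mathcal G)$ does not depend
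on $t\in(0,1]$. Letting $t\to0^+$ gives the assertion.
\end{proof}

\section{Integration}\label{integration}

In this section we assume that $\cT$ is reduced and that $\g q\ne0$. Consider the
$P$-module
$$
M=(\cF/\g h\cF)^L.
$$
Every regular orbital integral defines a functional on $M$.

\begin{lem}\label{injective}
The $P$-module $M$ is finitely generated, and multiplication by $Q$ is injective
on it.
\end{lem}

\begin{proof}
Filter $\cF$ by the degree of the polynomial factor. For $S\in\g s$, the
derivative of $|X|^2$ along $S$ is $4\tr(S[x,y])$. So $S$ raises the degree by
two, and on leading terms it multiplies by a nonzero multiple of $\tr(S[x,y])$.
Hence $\operatorname{gr}M$ is a quotient of $\cT$, and $M$ is finitely generated
by Lemma~\ref{cartan}.

Let $m\in M$ be nonzero. Represent it by $Fe^{-|X|^2}$, where $F$ is $L$-invariant
and of the least possible degree $e$. The leading form $F_e$ is then nonzero in
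$\cT$. Since $\cT$ is reduced, Lemma~\ref{cartan} provides a $\theta$-stable
Cartan subspace $\g c$ on which $F_e$ is not identically zero. The form $Q$ is
nondegenerate on $\g c\neq0$. Choose a regular $X\in\g c$ with
$Q(X)F_e(X)\ne0$.

The matrix $X$ commutes with its transpose. Therefore the norm attains its
minimum on the closed orbit $HX$ exactly along $LX$ \cite{RS}. As $t\to\infty$,
the probability measures proportional to $e^{-t^2|Z|^2}dO_X(Z)$ concentrate on
$LX$, and their moments stay bounded. Hence
$$
\lim_{t\to\infty}t^{-e}\,
\frac{\int F(tZ)\,e^{-t^2|Z|^2}\,dO_X(Z)}{\int e^{-t^2|Z|^2}\,dO_X(Z)}
=F_e(X)\ne0 .
$$
So $O_{tX}(m)\ne0$ for large $t$, and $O_{tX}(Qm)=t^2Q(X)\,O_{tX}(m)\ne0$.
\end{proof}

Let $\mathcal I$ be the space of $H$-invariant tempered distributions on $\g q$.
Let $\mathcal I_{nil}\subset\mathcal I$ consist of those annihilated by some
power of $\g m$.

\begin{prop}\label{division}
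Multiplication by $Q$ maps $\mathcal I_{nil}$ onto itself.
\end{prop}

\begin{proof}
Invariance under $H$ means invariance under $\g h$ and $L$. So
Proposition~\ref{comparison} identifies $\mathcal I_{nil}$ with the union of the
spaces $(M/\g m^kM)^*$. Let $T\in(M/\g m^kM)^*$. By Lemma~\ref{injective}, the
rule $Qm\mapsto T(m)$ defines a functional on $QM$. By the Artin--Rees lemma,
$QM\cap\g m^jM\subset Q\g m^kM$ for large $j$. Hence this functional extends to
some $T'\in(M/\g m^jM)^*$, and $QT'=T$.
\end{proof}

\section{Proof of Theorem \ref{conditional}}\label{density}

We begin with the usual descent. Let $Y$ be $\g q$ or $G/H$. Let
$p=(p_1,\dots,p_l):Y\to\R^l$ be given by real generators of the ring of
invariant polynomial functions. On $\g q$ we take them to be homogeneous of
positive degree.

\begin{lem}\label{descent}
Let $f\in\cK$. Suppose that density holds for $\g q_z$ whenever $Hz$ is closed
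and $p(z)$ lies in the closure of $p(\operatorname{supp}f)$. Then every invariant
tempered distribution $T$ annihilates $f$.
\end{lem}

\begin{proof}
For $\chi\in C_c^\infty(\R^l)$, multiplication by $\chi(p)$ preserves $\cK$. If
$\chi=1$ near $0$, then $\chi(p/R)f\to f$ as $R\to\infty$. So we may assume that
$p(\operatorname{supp}f)$ is bounded.

The space of closed orbits is Hausdorff, and its map to $\R^l$ is proper with
finite fibers \cite{RS}. By the real form of Luna's slice theorem
\cite[\S2.3]{AG}, a closed orbit $Hz$ has a saturated semialgebraic neighborhood
$H\times_{H_z}B$, where $B$ is a saturated neighborhood of $0$ in $\g q_z$. Using
a partition of unity in the variable $p$, we may assume that $f$ is supported in
one such set, over a small neighborhood of $Hz$ in the space of closed orbits.

Write $f$ as the direct image of a Schwartz function on $H\times B$. Integrating
that function over $H$ gives $f^\flat\in\cS(B)$. The pullback of $T$ to
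$H\times B$ is the product of Haar measure and an $H_z$-invariant tempered
distribution $T^\flat$, and $T(f)=T^\flat(f^\flat)$. After multiplying
$T^\flat$ by an invariant cutoff function equal to $1$ on the support of
$f^\flat$, we may regard it as an invariant tempered distribution on $\g q_z$.
Regular orbits in $B$ correspond to regular orbits in $H\times_{H_z}B$, and the
orbital integrals of $f^\flat$ and $f$ are proportional. Hence
$T^\flat(f^\flat)=0$.
\end{proof}

By this lemma it is enough to treat $Y=\g q$. We use induction on the dimension
of $\g q/\g q^H$.

Write $\g q=\g q^H\oplus\g q'$ as an orthogonal sum. The first summand is central
in $\g g$. We have $\cT(\g q)=\C[\g q^H]\otimes\cT(\g q')$, and $\cK(\g q)$ is
the space of Schwartz functions on $\g q^H$ with values in $\cK(\g q')$. So
density for $\g q$ is equivalent to density for $\g q'$, and the preceding
sections apply to $\g q'$. Thus we may assume that $\g q^H=0$ and $\g q\ne0$. The
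induction hypothesis then applies to $\g q_z$ for all semisimple $z\ne0$.

Take $\chi\in C_c^\infty(\R^l)$ equal to $1$ near $0$, and put
$\chi_\epsilon=\chi(p/\epsilon)$. Lemma~\ref{descent} gives
\begin{equation}\label{cutoff}
T(f)=T(\chi_\epsilon f)\qquad(T\in\mathcal I,\ f\in\cK,\ \epsilon>0).
\end{equation}
Let $T$ have order $N$, and let $k>N$. For $q\in\g m^k$, the derivatives of
$\chi_\epsilon q$ of order at most $N$ are bounded by $\epsilon^{k-N}$ times a
fixed polynomial, for $\epsilon\le1$. Therefore
\begin{equation}\label{limit}
\lim_{\epsilon\to0^+}T(\chi_\epsilon f_1)=0\qquad(f_1\in\g m^k\cS).
\end{equation}

Let $\Box$ be the Laplacian of $Q$. The operators $\mathbf e=Q/2$ and
$\mathbf f=-\Box/2$ commute with $H$ and generate a copy of $\g{sl}_2$. Both
preserve $\cK$. For $\Box$ this holds because $O_X(\Box f)$ is obtained from
$O_X(f)$ by applying a differential operator, the radial part, on the regular set
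of each Cartan subspace. Hence the space
$$
E=\{T|_{\cK};\ T\in\mathcal I\}
$$
is an $\g{sl}_2$-module. We want to show that it is zero.

\begin{lem}\label{finite}
The module $E$ is a direct sum of finite-dimensional $\g{sl}_2$-modules.
\end{lem}

\begin{proof}
By (\ref{cutoff}) and (\ref{limit}), $\mathbf e$ acts locally nilpotently on $E$.

Define the Fourier transform by means of $Q$. Let $X$ be regular with
$Q(X)\ne0$, and let $v\in E$ be the restriction of $\widehat{O_X}$. Then
$\mathbf fv=cv$ with $c\ne0$, and $\mathbf e^kv=0$ for some $k$. The operator
$(\operatorname{ad}\mathbf f)^{2k}(\mathbf e^k)$ is a nonzero multiple of
$\mathbf f^k$. Its value on $v$ is $(\mathbf f-c)^{2k}\mathbf e^kv=0$. Hence
$v=0$. By continuity $\widehat{O_X}$ vanishes on $\cK$ for all regular $X$. In
other words, the Fourier transform preserves $\cK$.

The Fourier transform therefore acts on $E$, and it exchanges $\mathbf e$ and
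$\mathbf f$ up to scalars. So $\mathbf f$ is locally nilpotent too. An
$\g{sl}_2$-module on which both $\mathbf e$ and $\mathbf f$ are locally
nilpotent is a direct sum of finite-dimensional modules.
\end{proof}

The image of $\mathcal I_{nil}$ in $E$ is a submodule, and $\mathbf e$ is
surjective on it by Proposition~\ref{division}. But $\mathbf e$ is not surjective
on any nonzero direct sum of finite-dimensional modules. So $\mathcal I_{nil}$
annihilates $\cK$.

Finally, let $T\in\mathcal I$ have order $N$, let $k>N$, and let $f\in\cK$. After
averaging we may assume that $f$ is $L$-invariant. All $L$-invariant functionals
on the finite-dimensional space $\cS/(\g h\cS+\g m^k\cS)$ belong to
$\mathcal I_{nil}$, so they vanish on $f$. Thus $f=f_0+f_1$ with $f_0\in\g h\cS$
and $f_1\in\g m^k\cS$. The distribution $\chi_\epsilon T$ is invariant, so it
annihilates $f_0$. By (\ref{cutoff}) and (\ref{limit}),
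$$
T(f)=T(\chi_\epsilon f)=T(\chi_\epsilon f_1)\longrightarrow0 .$$
This proves Theorem~\ref{conditional}.\qed

\begin{proof}[Proof of Corollary \ref{cor1}]
By the Hahn--Banach theorem, the regular orbital integrals span a weakly dense
subspace of the invariant tempered distributions. By continuity, a dense set of
regular orbits is enough. Applying the Fourier transform gives (i).

In (ii), $g$ multiplies each $O_X$ by a positive number whose square is $1$. So
it fixes each $O_X$, and hence their limits. In (iii), the same argument shows
that $g\mapsto\sigma(g)^{-1}$ fixes all $H$-bi-invariant tempered distributions
on $G$. The archimedean Gelfand--Kazhdan criterion \cite[\S2.3]{AGS} says that
this implies the stated inequality.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor2}]
We may replace $H$ by its identity component. Let $A$ be a maximal torus among
those on which $\sigma$ acts by inversion. The set $HAH$ contains a dense open
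subset of $G$, and $\sigma(a)^{-1}=a$ for $a\in A$. So
Corollary~\ref{cor1}(iii) applies.

There is a Chevalley involution $C$ of $G$ which commutes with $\sigma$
\cite{Ad}; it preserves $H$. For semisimple $g$, the element $C(g)$ is conjugate
to $g^{-1}$. Comparing characters gives $\pi\circ C\simeq\tilde\pi$. Hence the
two factors in the inequality are equal.
\end{proof}

\section{Proof of Lemma \ref{reduced}}\label{proofreduced}

In this section $(G,H)$ is a classical pair. We will exhibit elements which span
$\cT$ and are linearly independent as functions on its complex points.

\subsection*{A normal form}

Choose a positive involution $\dagger$ of $\mathcal A$ commuting with $*$ and
$\sigma$. The automorphism $\theta(a)=(a^\dagger)^*$ restricts to a Cartan
involution of $G$. The maps $\sigma$, $\theta$ and $*$ define an action of
$\Gamma=(\mathbb Z/2)^3$ on $\mathcal A_\C$. The group $L_\C$ consists of the $g$
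fixed by $\sigma$ and $\theta$ with $gg^*=1$. The variables $x$ and $y$ range over
two eigenspaces of $\Gamma$. Their characters restrict to a basis of the
character group of $\langle\sigma,\theta\rangle$.

Everything splits as a product over the $\Gamma$-orbits on the set of simple
factors of $\mathcal A_\C$. So we may assume that there is one orbit, and project
to one factor $\operatorname{End}(W)$. Let $\Sigma\subset\Gamma$ be the stabilizer
of this factor, and let $\Sigma_0=\Sigma\cap\langle\sigma,\theta\rangle$. Lift
generators of $\Sigma_0$ to involutions of $W$.

If the lifts commute, they grade $V=W$ by the character group $I$ of $\Sigma_0$.
If they anticommute, then $W=V\otimes\C^2$, and $x,y$ are endomorphisms of $V$
tensored with two fixed anticommuting involutions of $\C^2$. In both cases an
element of $\Sigma\setminus\Sigma_0$, if there is one, is the adjoint operation of
a symmetric or alternating form. It takes each lift to plus or minus itself. We
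arrive at the following data.

\begin{itemize}
\item An elementary abelian $2$-group $I$ and a graded space
$V=\bigoplus_{v\in I}V_v$, with $d_v=\dim V_v$.
\item Homogeneous endomorphisms $x,y$ of $V$, whose degrees generate $I$. We call
the degree in $I$ of a monomial in $x,y$ its {\em shift}.
\item The equation $xy=yx$ (the {\em commuting case}), or else $I=0$ and
$xy=-yx$ (the {\em anticommuting case}).
\item Possibly a nondegenerate form with
$\langle a,b\rangle=\kappa\langle b,a\rangle$, $\kappa=\pm1$. It pairs $V_v$
with $V_{v+\delta}$ for a fixed $\delta\in I$, and each of $x,y$ has a prescribed
sign under the adjoint operation.
\end{itemize}
The group $L_\C$ consists of all automorphisms of $V$ preserving the grading and
the form.

When there is a form, each monomial $w=x^ay^b$ has adjoint $\varsigma(w)w$, where
the sign $\varsigma(w)$ depends only on $a,b$ modulo $2$. We call $w$
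{\em alternating} if it has shift $\delta$ and $\kappa\varsigma(w)=-1$. Such a
$w$ defines an alternating form on every $V_v$. The monomial $1$ is allowed.
When there is no form, no monomial is alternating, and conditions involving
$\delta$ or $\varsigma$ are to be ignored. In the anticommuting case with a form,
$\varsigma(xy)=-\varsigma(x)\varsigma(y)$. So either one or three of $1,x,y,xy$
are alternating.

\subsection*{Basic traces}

By the first fundamental theorem of invariant theory \cite{Pr}, $\cT$ is
generated by the traces $\tr_v(w)$ on $V_v$ of nonconstant monomials $w$ of shift
$0$. Cyclicity of the trace and passage to adjoints give the following rules.
\begin{itemize}
\item In the commuting case, $\tr_v(w)$ is unchanged if $v$ is translated by the
shift of a letter occurring in $w$.
\item If there is a form, $\tr_v(w)=\varsigma(w)\tr_{v+\delta}(w)$.
\item In the anticommuting case, $\tr(x^ay^b)=0$ if $a,b>0$ are not both even.
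\end{itemize}

For a nonempty set $J\subset\{x,y\}$, let $I_J\subset I$ be generated by the
shifts of its letters. A {\em type} is a pair $j=(J,c)$, where $c$ is a coset of
the subgroup generated by $I_J$ and $\delta$. There is exactly one type with
$|J|=2$, which we call {\em interior}. The others are {\em axial}. For each type
fix $v_j\in c$. The {\em basic traces} of type $j$ are the $\tr_{v_j}(w)$, where
\begin{itemize}
\item $w$ has shift $0$ and involves exactly the letters of $J$;
\item $\varsigma(w)=1$ if $\delta\in I_J$;
\item both exponents of $w$ are even if $j$ is interior and $xy=-yx$.
\end{itemize}
By the rules above, the trace of any nonconstant monomial is zero or, up to sign,
a basic trace.

We attach a {\em size} $n_j$ to each type. For the interior type in the
anticommuting case, $n_j=4$ if three of $1,x,y,xy$ are alternating, and $n_j=2$
otherwise. For all other types, $n_j=2$ if some monomial in the letters of $J$ is
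alternating, and $n_j=1$ otherwise.

\begin{lem}\label{models}
For each type $j=(J,c)$ there is a graded space $N_j$, with a form if $V$ has
one, of dimension $n_j$ in the degrees in $c$ and $0$ in the others. It carries a
solution of the equations above, depending linearly on a parameter
$\xi\in\C^J$, in which the letters outside $J$ act by zero. On this solution, a
basic trace $\tr_{v_j}(w)$ of type $j$ is a nonzero constant times $w(\xi)$.
\end{lem}

\begin{proof}
Leave aside the interior type in the anticommuting case for the moment. Let $N$
have a basis $e_i$, $i\in I_J$, with $e_i$ in degree $v_j+i$. Let each letter of
$J$ act by translation of the index, multiplied by its coordinate in $\xi$. If
there is no form, take $N_j=N$. If $\delta\notin I_J$ or $n_j=2$, take the
hyperbolic space $N\oplus N^*$.

In the remaining case, all monomials in $J$ of shift $\delta$ have
$\varsigma=\kappa$. So $\varsigma$ descends to a character of $I_J$ with
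$\varsigma(\delta)=\kappa$. Take $N_j=N$ with
$\langle e_i,e_{i+\delta}\rangle=\varsigma(i)$.

For the interior type in the anticommuting case, let $x,y$ act on $N=\C^2$ as
multiples of two anticommuting involutions. If there is no form, take $N_j=N$.
Otherwise, $N$ has a nondegenerate form giving $x,y$ the prescribed adjoints.
Exactly one of the four forms obtained by composing it with $1,x,y,xy$ is
alternating. So it has symmetry $\kappa$ precisely when $n_j=2$, and then we take
$N_j=N$. If $n_j=4$, take $N\oplus N^*$. The traces are read off directly in each
case.
\end{proof}

We call a product of basic traces {\em admissible} if, for each $v\in I$, the sum
of the sizes of the factors whose coset contains $v$ is at most $d_v$. This means
exactly that the orthogonal sum of the corresponding spaces $N_j$ embeds in $V$.

\begin{lem}\label{independent}
The admissible products are linearly independent as functions on the complex
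points of $\operatorname{Spec}\cT$.
\end{lem}

\begin{proof}
Suppose there is a nontrivial relation. Among the products occurring in it,
consider those with the largest number $m$ of factors. Among these choose one
with the fewest interior factors, and let $j_1,\dots,j_m$ be its types. Evaluate
the relation on $N_{j_1}\oplus\dots\oplus N_{j_m}$, with parameters
$\xi_1,\dots,\xi_m$, extended by zero to $V$. Keep only the terms which involve
every $\xi_i$.

Each basic trace evaluates to a sum over $i$ of polynomials in $\xi_i$ without
constant term. So a product contributes only if it has $m$ factors, matched
bijectively with the summands. An axial summand can be matched only with a factor
of its own type. By the minimality of the number of interior factors, a
contributing product has exactly the types $j_1,\dots,j_m$. All its axial factors
are then used on axial summands.

By Lemma~\ref{models}, the contribution of such a product is a nonzero multiple
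of $w_1(\xi_1)\cdots w_m(\xi_m)$, symmetrized over the parameters of equal type.
These polynomials are linearly independent for distinct products, which is a
contradiction.
\end{proof}

\subsection*{Admissible products span}

Let $\Pi$ be the vector space having the basic traces as a formal basis. The
rules above allow us to regard $\tr_v$ as a linear map into $\C\oplus\Pi$. Let
$F_m\subset\cT$ be the span of the products of at most $m$ basic traces. All these
spaces are graded by polynomial degree. We complete them with respect to this
grading without changing notation.

\begin{lem}\label{relation}
Let $\Phi=\exp\sum_{i\ge1}c_it^i$, with $c_i\in(\C\oplus\Pi)[[\epsilon]]$. Suppose
that, modulo scalar power series, $c_1=\epsilon\pi_1$ and
$c_2=\pi_2+O(\epsilon)$. If the image of $\Phi$ over $\cT$ is a polynomial of
degree at most $d$ in $t$, then
$$
\pi_1^l\pi_2^k\in F_{l+k-1}\qquad\text{whenever }l+2k>d .
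$$
\end{lem}

\begin{proof}
The coefficient of $\epsilon^lt^{l+2k}$ in $\Phi$ vanishes in $\cT$. Consider a
term in it with $a$ nonscalar factors from $c_1$ and $b$ nonscalar factors from
the other $c_i$. Then $a\le l$ and $a+2b\le l+2k$. So $a+b\le l+k$, with equality
only for the term $\pi_1^l\pi_2^k/(l!\,k!)$.
\end{proof}

We will apply the lemma to pairs $(\pi_1,\pi_2)$ which are Zariski dense in a
product $\Pi_1\times\Pi_2$ of graded subspaces, after truncation at any degree.
Polarization then gives $\Pi_1^l\Pi_2^k\subset F_{l+k-1}$.

\begin{lem}\label{span}
A product of $m$ basic traces which is not admissible lies in $F_{m-1}$.
\end{lem}

\begin{proof}
Fix a degree $v$ at which admissibility fails. We may discard the factors whose
coset does not contain $v$. The others are, up to sign, traces on $V_v$.

Let $\Lambda$ be the completed span of the alternating monomials. Identify
$V_{v+\delta}$ with $V_v^*$. Then $u,u'\in\Lambda$ give skew matrices
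$U:V_v\to V_v^*$ and $U':V_v^*\to V_v$. For an invertible endomorphism $B$ of
$V_v^*$,
\begin{equation}\label{pfaffian}
\Pf\begin{pmatrix}U&B\\-{}^tB&U'\end{pmatrix}^{\!2}
=\det(B)^2\det\bigl(1+{}^tB^{-1}U'B^{-1}U\bigr).
\end{equation}
We normalize Pfaffians so that they equal $1$ at $t=0$. Their logarithms are then
series of traces. There are three cases.

\medskip\noindent
{\em Case 1: either $xy=yx$, or there is a form and no type has size $4$.}
Let $f$ be a series of shift $0$ without constant term. Let $\Phi$ be the Pfaffian
in (\ref{pfaffian}), with $U$ replaced by $t^2U$ and with
${}^tB=1+t\epsilon f$. If there is no form, take $U=U'=0$. A term of this Pfaffian
with $k$ entries from $U$ has $d_v-2k$ entries from $B$. So $\Phi$ has degree at
most $d_v$ in $t$. Lemma~\ref{relation} applies with
$$
\pi_1=\tr_vf,\qquad\pi_2=\pm\tfrac12\tr_v(uu')
$$
modulo scalars.

The element $\pi_1$ is an arbitrary combination of basic traces on $V_v$. The
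element $\pi_2$ lies in the span $\Pi_2$ of those of size $2$, because the letters
of $uu'$ include those of $u$. We claim that the elements $\pi_2$ are dense in
$\Pi_2$.

For each set $J$ whose types have size $2$, choose an alternating
$u_J\in\{1,x,y,xy\}$ in the letters of $J$. The monomial of any basic trace of
such a type equals $\pm u_Ju'$ with $u'$ alternating. If some axial type has size
$2$, its $u_J$ also serves for the interior type. So we can arrange that $u_J$
takes at most two values $u_0,u_0'$. The differential of
$(u,u')\mapsto\tr_v(uu')$ at $(u_0,u_0')$ then maps onto $\Pi_2$ modulo scalars.
After truncation at any degree this is a polynomial map of finite-dimensional
spaces with surjective differential, so its image is dense.

Hence a product of $l$ factors of size $1$ and $k$ factors of size $2$ lies in
$F_{l+k-1}$ when $l+2k>d_v$.

\medskip\noindent
{\em Case 2: $xy=-yx$ and there is no form.}
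The axial types have size $1$ and the interior type has size $2$. For
$g\in\C[[x^2,y^2]]$ put
$$
\Phi=\det\bigl(1+t(\epsilon f+xyg)\bigr).
$$
Since $\tr(xyg)=0$, Lemma~\ref{relation} applies with $d=d_v$, $\pi_1=\tr f$ and
$\pi_2=\frac12\tr(x^2y^2g^2)$. Every unit of $\C[[x^2,y^2]]$ is a square. So the
elements $\pi_2$ are dense in the span of the interior basic traces, and we
conclude as before.

\medskip\noindent
{\em Case 3: $xy=-yx$ and three of $1,x,y,xy$ are alternating.}
The axial types have size $2$ and the interior type has size $4$. One of the pairs
$(1,xy)$ and $(x,y)$ consists of alternating monomials; call it $(u_0,u_0')$. The
monomial of every basic trace is, up to sign, the product of $u_0$ or $u_0'$ with
an alternating monomial.

Let $g\in\C[[x^2,y^2]]$ be a unit. The map $(u,u')\mapsto\tr(uu')$ vanishes at
$(u_0,u_0'g)$, and its differential there is onto $\Pi$ modulo scalars. Given
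$\pi\in\Pi$, we can therefore solve
$$
\tr\bigl(u(\epsilon)u'(\epsilon)\bigr)=\epsilon\pi\quad\text{modulo scalars},
\qquad u(0)=u_0,\quad u'(0)=u_0'g,
$$
order by order in $\Lambda[[\epsilon]]$. Let $\Phi$ be the Pfaffian in
(\ref{pfaffian}), with $U$ replaced by $tU$ and $B=1$. It has degree at most
$d_v/2$ in $t$. Lemma~\ref{relation} applies with $\pi_1=\pm\frac12\pi$ and
$\pi_2=\pm\frac14\tr(x^2y^2g^2)$. Hence a product of $l$ axial and $k$ interior
factors lies in $F_{l+k-1}$ when $2l+4k>d_v$.
\end{proof}

By Lemma~\ref{span} and induction on the number of factors, the admissible
products span $\cT$. By Lemma~\ref{independent}, no nonzero element of $\cT$
vanishes at all complex points. This proves Lemma~\ref{reduced} for classical
pairs.\qed

\appendix

\section{Connected Complex Groups}\label{appendix}

Here we finish the proof of Lemma~\ref{reduced} by treating complex pairs of
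classical type. For such a pair $L_\C\simeq H$, and $\cT$ is the ring of
$H$-invariant functions on the scheme
$$
\{(x,y)\in\g q\times\g q;\ [x,y]=0\}.
$$
A subring of a reduced ring is reduced, so we may assume that $H$ is connected.
Then $\cT$ depends only on the Lie algebras. It is the tensor product of a
polynomial ring and the rings attached to the irreducible factors of
$(\g g,\sigma)$.

Up to central summands, each factor comes from a classical pair whose subgroup has
been replaced by its identity component. That subgroup is already connected except
for the pairs
$$
(GL_n,O_n),\qquad(O_{p+q},O_p\times O_q),\qquad(O_n\times O_n,O_n).
$$
In these cases $\cT=\bigoplus_\chi\cT^\chi$, where $\chi$ runs over the characters
of the component group. The nilradical splits accordingly, and its part in
$\cT^1$ is zero by Section~\ref{proofreduced}.

Let $\chi\ne1$. By the first fundamental theorem, $\cT^\chi$ is spanned by products
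of traces with complete contractions of volume tensors against monomials in $x,y$.
There is one volume tensor for each orthogonal factor on which $\chi$ is
nontrivial. The traces can be omitted. Indeed, multiplying a volume tensor by
$\tr w$ is the same as applying $w$ to each of its indices in turn and summing.
For the second pair, note also that the traces of a nonconstant monomial on the
two blocks are equal.

A contraction vanishes if it joins two indices of the same volume tensor by a
symmetric monomial. For the first pair all monomials are symmetric, so
$\cT^\chi=0$. For the second pair all even monomials are symmetric. So
$\cT^\chi=0$ unless $p=q$ and $\chi$ is the product of the two determinants. In
that case $\cT^\chi$ is spanned by the polarized determinants of the off-diagonal
blocks of $m=p$ odd monomials. For the third pair, $\cT^\chi=0$ unless $n=2m$, and
then it is spanned by the polarized Pfaffians of $m$ odd monomials.

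In both nonzero cases the spanning elements are symmetric in the monomials
$w_1,\dots,w_m$. Restrict them to pairs $(x,y)$ in the standard Cartan subspace,
with coordinates $\xi_1,\dots,\xi_m\in\C^2$. They become nonzero multiples of the
symmetrizations of $w_1(\xi_1)\cdots w_m(\xi_m)$, which are linearly independent.
So $\cT^\chi$ contains no nonzero nilpotent element.\qed

\end{document}
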